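\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\title[Unique factorization without cancellation]{Unique factorization without cancellation: direct sums of hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study isolated hypersurface singularities that have an equation $f(x)+h(y)=0$ in separated variables. Any two such presentations of one singularity have a common refinement. It follows that every isolated hypersurface singularity has well-defined prime factors. We also determine when two singularities $f(x)=h(y)$ with matching summands are isomorphic. The answer is governed by the Brian\c{c}on--Skoda exponents of $f$ and $h$. As an application we settle Arnold's cancellation problem for contact equivalence: a summand can always be cancelled if and only if it is quasi-homogeneous, whereas the prime factors of the other summand are determined in every case.
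\end{abstract}

\maketitle

\section{Introduction}

Let $f(x)$ and $h(y)$ be holomorphic germs with isolated critical points, in disjoint sets of variables. Their \emph{direct sum}, or Thom--Sebastiani sum \cite{ST}, is
$$(f\oplus h)(x,y)=f(x)+h(y).$$
Many invariants of $f\oplus h$ can be computed from the summands. The reverse question appears among Arnold's problems of 1975 \cite{Arn}: does one have
\begin{equation}\label{Equ:cancel}
f\oplus h\sim g\oplus h\quad\Longrightarrow\quad f\sim g\ ?
\end{equation}
In this article $\sim$ denotes contact equivalence, that is, isomorphism of the hypersurface germs.

For homogeneous forms of degree at least three, direct sum decompositions are unique by a theorem of Harrison \cite{Har}. Horst \cite{Hor} proved cancellation for tensor products of Artinian local algebras, and Hauser and M\"uller \cite{HM} proved it for products of analytic space germs. Together with the theorem of Mather and Yau \cite{MY}, these results give (\ref{Equ:cancel}) when $h$ is quasi-homogeneous, because the Tjurina algebra of $f\oplus h$ is then a tensor product. In general it is only the quotient
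$$(Q_f\otimes Q_h)/(f\otimes 1+1\otimes h)$$
of the tensor product of the Milnor algebras, and these theorems do not apply. We know of no earlier treatment of this case.

The first part of the article describes the isomorphisms between direct sums. Call a germ \emph{prime} if it is not equivalent to a direct sum. Splitting a germ, then splitting its summands, and so on, one arrives at a list of primes. We show that this list is unique (Theorem \ref{Thm:primes}). The isomorphism type of a sum contains more information than this list. Let $e(f)$ be the least $k\ge1$ such that $f^k$ lies in the Jacobian ideal of $f$. We prove that the hypersurface $f(x)=h(y)$ records exactly the following: $f$ modulo $f^{e(h)}$ and $h$ modulo $h^{e(f)}$, up to coordinate changes and a common reparametrization of their values (Theorem \ref{Thm:matched}).

The second part contains two applications. First, (\ref{Equ:cancel}) holds for all $f$ and $g$ if and only if $h$ is quasi-homogeneous. For arbitrary $h$ it holds whenever $f$ is prime, and it always holds up to a $\mu$-constant deformation (Theorem \ref{Thm:cancel}). Second, a singularity in $\C^8$ shows that the repeated splitting in the definition of prime factors is necessary: decompositions with the maximal number of summands need not be unique.

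\section{Setting and three lemmas}

A \emph{germ} is an element $f\in\m^3\subseteq\C\{x\}$ with an isolated critical point. Quadratic terms are dealt with in Remark \ref{Rem:quad}. The zero function in no variables is the \emph{trivial} germ. We write $J_f$ for the Jacobian ideal and put
$$I_f=(f)+J_f,\qquad Q_f=\C\{x\}/J_f,\qquad T_f=\C\{x\}/I_f,\qquad \Sing f=\Spec T_f .$$
Since $I_f\subseteq\m^2$, the embedding dimension of $\Sing f$ is the number of variables. We use the following classical facts, see also \cite{GLS}.
\begin{itemize}
\item One has $f\sim g$ if and only if $T_f\cong T_g$ \cite{MY}.
\item The Milnor number $\mu(f)=\dim Q_f$ is a contact invariant.
\item One has $e(f)=1$ if and only if $f$ is quasi-homogeneous in suitable coordinates \cite{Sai71}. In this case every germ contact equivalent to $f$ is right equivalent to $f$.
\item For a germ in $n\geq1$ variables, $e(f)\le n$ \cite{BS}.
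\end{itemize}

\begin{defin}
For $k\ge1$ we write $f\simeq_k g$ if $g\circ\Phi=uf$ for a coordinate change $\Phi$ and a unit $u\in1+(f^{k-1})$. Thus $\simeq_1$ is contact equivalence. An automorphism of $(\C^n\times\C^m,0)$ is \emph{block diagonal} if its differential at $0$ preserves both factors.
\end{defin}

The first lemma is a variant of the triviality lemma, see \cite{Sai80} and \cite[Lemma 2.1]{Fab}. The latter paper combines it with Nakayama's lemma to separate the variables of a product $g\cdot h$. We use the same combination for sums.

\begin{lem}[Triviality]\label{Lem:triv}
Let $f(x)$ and $h(y)$ be nontrivial germs.
\begin{enumerate}
\item[(a)] If $g\in I_f^3$, then $I_{f+g}=I_f$, and $(f+g)\circ\Phi$ is a unit multiple of $f$ for some $\Phi\equiv\id\bmod I_f$.
\item[(b)] If $j\geq 1$, $af^{j-1}\in\m$ and $af^j\in I_fJ_f+(f^{j+1})$, then $(f+af^j)\circ\Phi\in f+(f^{j+1})$ for some $\Phi\equiv\id\bmod I_f$.
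\item[(c)] If $f\simeq_{e(h)}g$, then $f\oplus h\sim g\oplus h$ by a block diagonal map.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F_s$, $s\in[0,1]$, be an analytic family. Suppose that, locally in $s$,
$$\partial_sF_s+\xi_s(F_s)\in(F_s^k)$$
for vector fields $\xi_s$ with coefficients in a fixed ideal $\fb\subseteq\m$. Their flow $\Phi_s$ is the identity modulo $\fb$, and $w_s=F_s\circ\Phi_s$ satisfies an equation $\partial_sw_s=c_sw_s^k$. Hence $w_s=w_0\exp\int_0^s c_rw_r^{k-1}dr$. Covering $[0,1]$ by finitely many intervals gives $F_0\simeq_kF_1$, by a composite of such flows.

(a) Take $F_s=f+sg$. The element $g$ and its partial derivatives lie in $I_f^2\subseteq\m I_f$. So $I_{F_s}=I_f$ by Nakayama's lemma, locally in $s$. Therefore $g\in I_fJ_{F_s}+(F_s)$, and we may use $\fb=I_f$ and $k=1$.

(b) Take $F_s=f+saf^j$, a unit multiple of $f$. Then $I_{F_s}=I_f$ and $J_{F_s}+(F_s^j)=J_f+(f^j)$. Multiplying these two equalities gives
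$$I_fJ_{F_s}+(F_s^{j+1})=I_fJ_f+(f^{j+1}).$$
This ideal contains $\partial_sF_s$, so we may use $\fb=I_f$ and $k=j+1$.

(c) Put $e=e(h)$. We may assume $g=\exp(v)f$ with $v\in(f^{e-1})$. Take $F_s=\exp(sv)f+h$, so that $\partial_sF_s\in(f^e)\subseteq(F_s,h^e)$. Write $h^e=\eta(h)=\eta(F_s)$ with a vector field $\eta$ in the variables $y$. As $\eta$ is tangent to the isolated singularity $h=0$, it vanishes at the origin. We may thus take $k=1$, with $\xi_s$ a multiple of $\eta$. The flow fixes $x$ and preserves $\{y=0\}$, so it is block diagonal.
\end{proof}

In an Artinian algebra an element with zero differential need not be constant (cf.~\cite{Rei}). The class of $f$ in $Q_f$ is an example when $e(f)>1$, and this is the main difficulty below.

\begin{defin}
Let $A$ be an Artinian local $\C$-algebra with residue field $\C$. An element $c\in\m_A$ is \emph{stationary} if $dc=0$ in $\Omega^1_A$. A surjection $A\to\bar A$ is \emph{admissible} if it is a composite of surjections whose kernels are generated by stationary elements.
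\end{defin}

Homomorphisms preserve stationary elements, and $Q_f\to T_f$ is admissible. Since $A$ has finite length, it has an admissible quotient without nonzero stationary elements.

\begin{lem}[Rigidity]\label{Lem:rigid}
Let $\pi:A\to\bar A$ be admissible, and let $B$ be an Artinian local $\C$-algebra with residue field $\C$. Let $\alpha:A\to\bar A\otimes B$ be a homomorphism that reduces to $\pi$ modulo $\m_B$. Then $\alpha(\m_A)\subseteq\m_{\bar A}\otimes B$, and $\alpha(c)=\pi(c)\otimes1$ for every stationary $c\in A$.
\end{lem}

\begin{proof}
We show by induction on $\dim B$ that $\alpha=\exp(\delta)\circ\pi$ for some $\delta\in\Der(\bar A)\otimes\m_B$. Choose $0\ne\varepsilon\in\m_B$ with $\varepsilon\m_B=0$. By induction there is a $\delta$ with
$$\exp(-\delta)\circ\alpha=\pi+\varepsilon\theta,$$
where $\theta:A\to\bar A$ is a derivation. Such a derivation kills every ideal generated by stationary elements of $\ker\pi$. So $\theta$ descends, one surjection at a time, to a derivation of $\bar A$. Then $\alpha=\exp(\delta+\varepsilon\theta)\circ\pi$.

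The assertion on stationary elements follows at once. For the other one, note that every derivation $\theta$ of $\bar A$ preserves the maximal ideal. Indeed, if $a^r=0\ne a^{r-1}$, then $ra^{r-1}\theta(a)=0$, so $\theta(a)$ is not a unit.
\end{proof}

\begin{lem}[Retraction]\label{Lem:retr}
Let $A$ be as above and let $t\in\m_A$ with $t^j\ne0$, where $j\geq0$. There is a linear map $\rho:A\to\C[\tau]/(\tau^{j+1})$ with
$$\rho(1)=1,\qquad\rho(ta)=\tau\rho(a),\qquad\rho(\m_A)\subseteq(\tau).$$
\end{lem}

\begin{proof}
By Nakayama's lemma there is a linear form $\ell$ on $A$ with $\ell(t^j)=1$ and $\ell(\m_At^j)=0$. Put $\rho_0(a)=\sum_{i=0}^j\ell(at^{j-i})\tau^i$. Then $\rho_0(ta)=\tau\rho_0(a)$, and the constant term of $\rho_0(a)$ is the residue class of $a$. Take $\rho=\rho_0/\rho_0(1)$.
\end{proof}

\section{Isomorphisms of direct sums}

We first compare two arbitrary splittings of one hypersurface. Then we examine the case in which their summands correspond to each other.

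\subsection{Two splittings - refinement}

Let $(x,y)$ and $(x',y')$ be two coordinate systems on $(\C^N,0)$, with local ring $\calo$. Suppose that
\begin{equation}\label{Equ:two}
F=f(x)+h(y)\quad\text{is a unit multiple of}\quad f'(x')+h'(y'),
\end{equation}
where all four germs are nontrivial. (Primes on $f$ and $h$ never denote derivatives.) The singular scheme $Z=\Spec A$ is defined by
$$I=(f+h)+J_f+J_h=(f'+h')+J_{f'}+J_{h'}.$$
It contains $Z_f=Z\cap\{y=0\}=\Sing f$. Define $Z_h$, $Z_{f'}$ and $Z_{h'}$ in the same way.

The next proof exchanges coordinates between two points of $Z$, as in refinement theorems for direct products \cite{CJT}. Here the exchange is possible only when $f'$ has the same value at both points.

\begin{proposition}\label{Prop:refine}
In the situation {\rm(\ref{Equ:two})} one has $f\sim p\oplus q$ for possibly trivial germs $p,q$ with
$$\Sing p\cong Z_f\cap Z_{f'},\qquad\Sing q\cong Z_f\cap Z_{h'}.$$
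Suppose moreover that $\{y=0\}$ and $\{y'=0\}$ have the same tangent space. Then $y'(x,0)\equiv0\bmod I_f$, and $f'\circ\Phi$ is a unit multiple of $f$ for an isomorphism $\Phi\equiv x'(x,0)\bmod I_f$.
\end{proposition}

\begin{proof}
Put $T=T_f$ and let $\kappa,\lambda$ be the images of the tuples $x',y'$ in $T$. Set
$$t=f'(\kappa)=-h'(\lambda),\qquad B=(T\otimes T)/(t\otimes1-1\otimes t).$$
Regard $y=y(x',y')$ as a tuple of power series. We first show that
\begin{equation}\label{Equ:mix}
y(\kappa\otimes1,\,1\otimes\lambda)=0\quad\text{in }B.
\end{equation}
Choose an admissible quotient $Y$ of $T_h$ without nonzero stationary elements. Let $\tilde\kappa,\tilde\lambda$ be the images of $x',y'$ under the natural map $A\to T\otimes T_h\to T\otimes Y$. The element $f'(x')$ is stationary in $A$. Hence $f'(\tilde\kappa)$ lies in the kernel $T\otimes1$ of $1\otimes d:T\otimes Y\to T\otimes\Omega^1_Y$. Reducing modulo $\m_Y$ shows that
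$$f'(\tilde\kappa)=-h'(\tilde\lambda)=t\otimes1.$$
Let $\iota_1,\iota_2:T\otimes Y\to B\otimes Y$ be induced by the two maps $T\to B$. The substitution $x'\mapsto\iota_1\tilde\kappa$, $y'\mapsto\iota_2\tilde\lambda$ kills $J_{f'}$, $J_{h'}$ and $f'+h'$. So it defines a homomorphism $\beta:A\to B\otimes Y$, which modulo $\m_B$ is the natural map $A\to Y$. Lemma \ref{Lem:rigid}, applied to the composite $Q_h\to A\to B\otimes Y$, shows that the entries of $\beta(y)$ lie in $B\otimes\m_Y$. Reducing modulo $\m_Y$ gives (\ref{Equ:mix}).

Next consider the subalgebras $C_1=\C[\kappa]$ and $C_2=\C[\lambda]$ of $T$. Their spectra are subschemes of $\{y'=0\}$ and $\{x'=0\}$, respectively. Denote their tangent spaces by $V_1$ and $V_2$, and let $V$ be the tangent space of $\{y=0\}$.

Take $j$ maximal with $t^j\ne0$. Lemma \ref{Lem:retr} gives a $\C[t]$-linear map $\rho:T\to\C[t]$, and hence a linear map $B\to T$, $a\otimes b\mapsto a\rho(b)$. Applying it to (\ref{Equ:mix}) shows that the entries of $y(\kappa,0)$ lie in $tC_1\subseteq\m_{C_1}^2$. This means that $V_1\subseteq V$. By symmetry $V_2\subseteq V$. On the other hand, $Z_f$ has tangent space $V$ and is contained in $\Spec C_1\times\Spec C_2$. Therefore
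$$V=V_1\oplus V_2.$$

Choose submanifolds $W_1\subseteq\{y'=0\}$ and $W_2\subseteq\{x'=0\}$ such that $W_i$ contains $\Spec C_i$ and has tangent space $V_i$. Their product $W$, formed in the coordinates $(x',y')$, contains $Z_f$ and has tangent space $V$. So $W$ is a graph $y=\psi(x)$, where the entries of $\psi$ lie in $I_f$. Thus $F|_W=f+h(\psi)$ with $h(\psi)\in I_f^3$. By Lemma \ref{Lem:triv}(a) we have $\Sing(F|_W)=Z_f$ and
$$f\sim F|_W\sim p\oplus q,\qquad\text{where } p=f'|_{W_1},\quad q=h'|_{W_2}.$$
Furthermore $\Sing p=\Sing(F|_W)\cap\{y'=0\}=Z_f\cap Z_{f'}$, and likewise for $q$.

Under the additional hypothesis, $V_2=0$. Hence $\lambda=0$ and $W=\{y'=0\}$. We obtain $\Phi$ by composing $x\mapsto x'(x,\psi(x))$ with the map from Lemma \ref{Lem:triv}(a).
\end{proof}

\begin{defin}
A nontrivial germ is \emph{prime} if it is not contact equivalent to a direct sum of two nontrivial germs. A \emph{factorization} of a germ is a multiset of contact classes, defined recursively. The factorization of the trivial germ is empty, and that of a prime consists of its class. If $F\sim f\oplus h$ with $f,h$ nontrivial, then a factorization of $f$ together with one of $h$ is a factorization of $F$.
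\end{defin}

\begin{thm}\label{Thm:primes}
Every germ $F$ has exactly one factorization $P(F)$. In particular, $P(F)$ is a contact invariant and $P(f\oplus h)=P(f)+P(h)$.
\end{thm}

\begin{proof}
We use induction on the number of variables. Existence is clear, and so is uniqueness for primes. Suppose that $F\sim f\oplus h\sim f'\oplus h'$ with nontrivial summands. Apply Proposition \ref{Prop:refine} to each of the four summands:
$$f\sim p_{11}\oplus p_{12},\quad h\sim p_{21}\oplus p_{22},\quad f'\sim p'_{11}\oplus p'_{21},\quad h'\sim p'_{12}\oplus p'_{22}.$$
The singular schemes of $p_{ij}$ and $p'_{ij}$ are isomorphic to the same intersection in $Z$. So $p_{ij}\sim p'_{ij}$ by the theorem of Mather and Yau. The induction hypothesis now gives
$$P(f)+P(h)=\sum_{i,j}P(p_{ij})=P(f')+P(h').\qedhere$$
\end{proof}

\begin{cor}\label{Cor:block}
Consider a contact equivalence between $f\oplus h$ and $f'\oplus h'$, with nontrivial summands.
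\begin{enumerate}
\item[(a)] If $f$ and $h$ are prime, it is block diagonal after possibly interchanging $f'$ and $h'$.
\item[(b)] If $f$ and $h$ have no common prime factor and $P(f')=P(f)$, it is block diagonal.
\end{enumerate}
\end{cor}

\begin{proof}
In case (a), one of $p_{11},p_{12}$ and one of $p_{21},p_{22}$ is trivial. Since $f'$ and $h'$ are nontrivial, we may assume that these are $p_{12}$ and $p_{21}$. In case (b) we have $P(h')=P(h)$. Every prime factor of $p_{12}$ or $p_{21}$ would then be common to $f$ and $h$, so these two germs are again trivial. In both cases $Z_f$, $Z_f\cap Z_{f'}$ and $Z_{f'}$ have the same embedding dimension, and hence the same tangent space. The same holds for $Z_h$ and $Z_{h'}$.
\end{proof}

\subsection{Matching splittings - classification}

Here it is convenient to write the hypersurface as $f(x)=h(y)$. It does not change if both sides are composed with the same automorphism $\varphi$ of $(\C,0)$. The next theorem says that this observation and Lemma \ref{Lem:triv}(c) account for all coincidences.

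\begin{thm}\label{Thm:matched}
For nontrivial germs $f,f'\in\C\{x\}$ and $h,h'\in\C\{y\}$ the following are equivalent.
\begin{enumerate}
\item[(a)] A block diagonal automorphism $\Theta$ maps $\{f=h\}$ onto $\{f'=h'\}$.
\item[(b)] For some automorphism $\varphi$ of $(\C,0)$,
$$\varphi\circ f'\simeq_{e(h)}f\qquad\text{and}\qquad\varphi\circ h'\simeq_{e(f)}h.$$
\end{enumerate}
\end{thm}

\begin{proof}
By symmetry let $e(f)\le e(h)$.

Assume (b). We may suppose that $\varphi=\id$ and that $f'=f+af^{e(h)}$ is a unit multiple of $f$. Then $J_{f'}\subseteq J_f$, and equality holds because the Milnor numbers agree. So $e(f')=e(f)$, and two applications of Lemma \ref{Lem:triv}(c) give (a).

Assume (a). We may change the coordinates in $f'$ and $h'$ separately, and we may compose both with the same $\varphi$. Say that we are at \emph{stage $j$} if
$$f'=f+af^j\quad\text{and}\quad h'=h+bh^j$$
are unit multiples of $f$ and $h$, and $\Theta$ restricts to the identity on $Z_f$ and on $Z_h$. The last part of Proposition \ref{Prop:refine} brings us to stage $1$. If $e(f)=1$, then $f'$ is right equivalent to $f$ and we are done. So let $e(f)\ge2$.

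We claim that at a stage $j<e(h)$ one has
\begin{equation}\label{Equ:obstr}
(a-b(0))f^j\in I_fJ_f+(f^{j+1}).
\end{equation}
Let $I$ and $I'$ be the Tjurina ideals of $F=f-h$ and $F'=f'-h'$, so that $\Theta^*I'=I$. The form of $f'$ and $h'$ shows that
$$\fa:=I+(f^j)=(F,f^j,h^j)+J_f+J_h=I'+(f'^j).$$
The map $\Theta^*$ induces a homomorphism $Q_{f'}\to\calo/(I+(f))=T_f\otimes T_h$. Modulo $\m_{T_h}$ this is the projection onto $T_{f'}=T_f$. By Lemma \ref{Lem:rigid} it kills $f'$. Hence $\Theta^*f'\in I+(f)$, and so $\Theta^*\fa\subseteq\fa$.

Let $\fb=I_f\calo+(y)$ be the ideal of $Z_f$. The differential of $\Theta$ is the identity, so $\delta=\log\Theta^*$ is a derivation of the completion of $\calo$. It takes values in $\fb$ and preserves $\fa$. Consequently $\delta F\in\fb\fa$ and $\delta(\fb\fa)\subseteq\fb\fa$. Now $F'$ is a unit multiple of $\exp(-\delta)F$, so $F'\in(F)+\fb\fa$. This ideal is $\m$-primary, and therefore
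\begin{equation}\label{Equ:ab}
(a-b)f^j\in(F)+\fb\fa
\end{equation}
holds already in $\calo$.

Since $j<e(h)$, Lemma \ref{Lem:retr} applies to $h\in Q_h$. Substituting $\tau=f$, we obtain a $\C\{x\}$-linear map
$$\calo\longrightarrow\C\{x\}\otimes Q_h\xrightarrow{\ 1\otimes\rho\ }\C\{x\}/(f^{j+1}).$$
It kills $(F)+J_h\calo$ and sends $(y)$ into $(f)$. Thus it sends $\fb\fa$ into $I_f\cdot(J_f+(f^j))$. Applying it to (\ref{Equ:ab}) proves (\ref{Equ:obstr}). If $j<e(f)$, the same argument gives (\ref{Equ:obstr}) with $(f,a)$ and $(h,b)$ interchanged.

Now suppose that we are at a stage $j<e(f)$. Then $a(0)=b(0)$, for otherwise (\ref{Equ:obstr}) would give $f^j\in J_f$. Composing $f'$ and $h'$ with the inverse of $\tau\mapsto\tau+b(0)\tau^j$, we achieve $a(0)=b(0)=0$. By (\ref{Equ:obstr}) and its counterpart, Lemma \ref{Lem:triv}(b) applies to both germs and brings us to stage $j+1$.

In this way we reach stage $j=e(f)$, which proves (b) if $e(f)=e(h)$. If $e(f)<e(h)$, we arrange $b(0)=0$ once more. Then (\ref{Equ:obstr}) and Lemma \ref{Lem:triv}(b) give $f'\simeq_{e(f)+1}f$. Since $f^k\in I_fJ_f$ for all $k>e(f)$, the same lemma yields $f'\simeq_kf$ for every $k$.
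\end{proof}

By Corollary \ref{Cor:block}(a), Theorem \ref{Thm:matched} is a complete classification of the direct sums of two primes.

\section{Applications}

\subsection{The cancellation problem}

Cancellation fails because a direct sum remembers the relative scale of its summands.

\begin{lem}\label{Lem:scale}
If neither $f_1$ nor $f_2$ is quasi-homogeneous, then each contact class contains $f_1\oplus cf_2$ for only finitely many $c\in\C^*$.
\end{lem}

\begin{proof}
Put $F_c=f_1\oplus cf_2$ and pass to jets of order $k\ge\mu(f_1)\mu(f_2)$. Contact orbits of jets are locally closed algebraic sets. If one orbit contained infinitely many $F_c$, it would contain an open subset of this line. The direction $f_2$ would then be tangent to the orbit at some $F_c$ with $c\neq0$, so that
$$f_2\in I_{F_c}+\m^{k+1}=I_{F_c}.$$
Hence also $f_1\in I_{F_c}$. Now apply Lemma \ref{Lem:retr} to $t=-cf_2\in Q_{f_2}$ with $j=1$. It gives a $Q_{f_1}$-linear map $T_{F_c}\to Q_{f_1}/(f_1^2)$ that sends $1$ to $1$. Thus $f_1\in(f_1^2)$ in $Q_{f_1}$, which forces $e(f_1)=1$, a contradiction.
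\end{proof}

\begin{thm}\label{Thm:cancel}
Let $h$ be a germ.
\begin{enumerate}
\item[(a)] The implication {\rm(\ref{Equ:cancel})} holds for all germs $f,g$ if and only if $h$ is quasi-homogeneous.
\item[(b)] If $f\oplus h\sim g\oplus h$, then $P(f)=P(g)$, and $f$ and $g$ are joined by a path of germs with constant Milnor number.
\item[(c)] If in addition at most one prime factor of $f$, counted with multiplicity, is not quasi-homogeneous, then $f\sim g$.
\end{enumerate}
\end{thm}

\begin{proof}
(a) If $h\in J_h$, then $T_{f\oplus h}=T_f\otimes T_h$. Tensor factors of Artinian local $\C$-algebras can be cancelled \cite{Hor,HM}, so $T_f\cong T_g$ and $f\sim g$. For the converse, multiply by $c\in\C^*$ and permute the summands to get
$$(c^{-1}h\oplus h)\oplus h\ \sim\ (ch\oplus ch)\oplus h.$$
The germs in parentheses are equivalent to $h\oplus ch$ and $h\oplus h$. If $h$ is not quasi-homogeneous, Lemma \ref{Lem:scale} shows that they are inequivalent for all but finitely many $c$.

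(b) The first assertion follows from Theorem \ref{Thm:primes}. The contact group is path connected and $\mu$ is multiplicative on direct sums. By induction, every germ is therefore joined by a $\mu$-constant path to the direct sum of any representatives of its prime factors.

(c) It suffices to show that such an $f$ is equivalent to the direct sum of any representatives of $P(f)$. We use induction on the number of variables. If $f$ is not prime, write $f\sim f_1\oplus f_2$, where all prime factors of $f_2$ are quasi-homogeneous. By induction each $f_i$ is equivalent to the sum $s_i$ of the corresponding representatives. The germ $s_2$ is quasi-homogeneous, so $f_2$ is right equivalent to it. Lemma \ref{Lem:triv}(c) now gives $f\sim f_1\oplus s_2\sim s_1\oplus s_2$.
\end{proof}

\begin{exa}
(1) The germ $x^5+y^5+x^2y^2$ has Milnor number $11$ and Tjurina number $10$. So it cannot always be cancelled.

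(2) The bound in (c) is sharp. If $f_1$ and $f_2$ are not quasi-homogeneous, then
$$(f_1\oplus f_2)\oplus cf_1\ \sim\ (c^2f_1\oplus cf_2)\oplus cf_1,$$
and by Lemma \ref{Lem:scale} the germs in parentheses are inequivalent for general $c$.
\end{exa}

\begin{rem}\label{Rem:quad}
Theorems \ref{Thm:primes} and \ref{Thm:cancel} hold for all isolated critical points, with $z^2$ as one further prime. Indeed, by the splitting lemma any such $f$ is right equivalent to $z_1^2+\dots+z_r^2+f_0$ with $f_0\in\m^3$. Both $r$ and $T_{f_0}\cong T_f$ are contact invariants, and together they determine the class of $f$. Under direct sums the numbers $r$ add, and $(f\oplus h)_0=f_0\oplus h_0$.
\end{rem}

\subsection{Decompositions of maximal length}

One might hope that every singularity is a single direct sum of primes, or at least that its longest decompositions agree. Neither statement is true.

\begin{proposition}
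There is an isolated hypersurface singularity $X\subseteq(\C^8,0)$ with four prime factors that is not defined by a direct sum of four nontrivial germs. It is defined by two direct sums of three germs, and no summand of the first is equivalent to a summand of the second.
\end{proposition}

\begin{proof}
Let $a,b,c,d$ be the germs $x^5+y^k+x^2y^2$ for $k=5,6,7,8$. They have distinct Milnor numbers $k+6$ and are not quasi-homogeneous. Hence their exponents equal $2$. They are prime, because a sum of two germs in one variable each is quasi-homogeneous.

Put $f=a\oplus b$ and $h=c\oplus d$. In $Q_f=Q_a\otimes Q_b$ we have $f^2=2a\otimes b\ne0$ and $f^3=0$. So $e(f)=3$, and likewise $e(h)=3$. With $\chi(\tau)=\tau+\tau^2$, let $X=\{\chi\circ f=h\}$. This hypersurface is defined by each of
$$(\chi\circ f)\oplus(-c)\oplus(-d)\qquad\text{and}\qquad a\oplus b\oplus(-\chi^{-1}\circ h).$$
Its prime factors are $a,b,c,d$, and the six summands have different factorizations.

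We claim the following. If $a'\sim a$, $b'\sim b$ and $a'\oplus b'\simeq_3\omega\circ f$ for an automorphism $\omega=\omega_1\tau+\omega_2\tau^2+\cdots$, then $\omega_2=0$. To see this, write
$$g=(a'\oplus b')\circ\Phi\in\omega\circ f+(f^3).$$
Then $J_g\subseteq J_f$, and comparing Milnor numbers gives $J_g=J_f$. So $\Phi^*$ induces a map $Q_{a'}\to Q_a\otimes Q_b$. By Corollary \ref{Cor:block}(b), $\Phi$ is block diagonal. The reduction $Q_{a'}\to Q_a$ is therefore surjective, and hence bijective. Lemma \ref{Lem:rigid} shows that $\Phi^*a'\in Q_a\otimes1$. In the same way $\Phi^*b'\in1\otimes Q_b$. Their sum is
$$g=\omega_1(a\otimes1+1\otimes b)+2\omega_2\,a\otimes b,$$
so $\omega_2=0$. The same claim holds for $c$ and $d$.

Suppose now that $X$ is defined by a sum of four nontrivial germs. By Theorem \ref{Thm:primes}, $X\cong\{a'\oplus b'=c'\oplus d'\}$ with $a'\sim a,\dots,d'\sim d$. Corollary \ref{Cor:block}(b) and Theorem \ref{Thm:matched} give an automorphism $\omega$ with
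$$a'\oplus b'\simeq_3\omega\circ\chi\circ f,\qquad c'\oplus d'\simeq_3\omega\circ h.$$
By the claim, the quadratic coefficients of $\omega$ and $\omega\circ\chi$ both vanish. But these coefficients differ by $\omega_1\ne0$, a contradiction.
\end{proof}

\begin{thebibliography}{GLS07}

\bibitem[Arn04]{Arn}
V.~I. Arnold, \emph{Arnold's problems}. Springer, Berlin, and PHASIS, Moscow, 2004.

\bibitem[BS74]{BS}
J.~Brian\c{c}on and H.~Skoda, Sur la cl\^oture int\'egrale d'un id\'eal de germes de fonctions holomorphes en un point de $\C^n$. \emph{C. R. Acad. Sci. Paris S\'er. A} 278 (1974), 949--951.

\bibitem[CJT64]{CJT}
C.~C. Chang, B.~J\'onsson and A.~Tarski, Refinement properties for relational structures. \emph{Fund. Math.} 55 (1964), 249--281.

\bibitem[Fab12]{Fab}
E.~Faber, Towards transversality of singular varieties: splayed divisors. arXiv:1201.2186, 2012.

\bibitem[GLS07]{GLS}
G.-M. Greuel, C.~Lossen and E.~Shustin, \emph{Introduction to singularities and deformations}. Springer, Berlin, 2007.

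\bibitem[Har75]{Har}
D.~K. Harrison, A Grothendieck ring of higher degree forms. \emph{J. Algebra} 35 (1975), 123--138.

\bibitem[HM90]{HM}
H.~Hauser and G.~M\"uller, The cancellation property for direct products of analytic space germs. \emph{Math. Ann.} 286 (1990), 209--223.

\bibitem[Hor87]{Hor}
C.~Horst, A cancellation theorem for Artinian local algebras. \emph{Math. Ann.} 276 (1987), 657--662.

\bibitem[MY82]{MY}
J.~N. Mather and S.~S.-T. Yau, Classification of isolated hypersurface singularities by their moduli algebras. \emph{Invent. Math.} 69 (1982), 243--251.

\bibitem[Rei67]{Rei}
H.-J. Reiffen, Das Lemma von Poincar\'e f\"ur holomorphe Differentialformen auf komplexen R\"aumen. \emph{Math. Z.} 101 (1967), 269--284.

\bibitem[Sai71]{Sai71}
K.~Saito, Quasihomogene isolierte Singularit\"aten von Hyperfl\"achen. \emph{Invent. Math.} 14 (1971), 123--142.

\bibitem[Sai80]{Sai80}
K.~Saito, Theory of logarithmic differential forms and logarithmic vector fields. \emph{J. Fac. Sci. Univ. Tokyo} 27 (1980), 265--291.

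\bibitem[ST71]{ST}
M.~Sebastiani and R.~Thom, Un r\'esultat sur la monodromie. \emph{Invent. Math.} 13 (1971), 90--96.

\end{thebibliography}

\end{document}
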